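\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Main}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ep}{\varepsilon}
\newenvironment{pf}[1][Proof]{\par\noindent{\sc #1.} }{\hfill$\square$\par\medskip}
\title{Canonical Coordinates, Volume Growth and Curvature Decay of Positively Curved K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove three theorems on complete noncompact K\"ahler manifolds with positive bisectional curvature, with no assumption at infinity. The first gives a biholomorphism onto $\C^n$ whose growth is determined by the average scalar curvature. It is unique up to polynomial automorphisms. The second is the Cohn-Vossen type estimate conjectured by Yang and Yau, for all powers of the Ricci form. The third relates volume to curvature: for $n\le\alpha<2n$, the volume of balls grows like $r^\alpha$ if and only if the average scalar curvature decays like $r^{-\alpha/n}$. The proofs start from the K\"ahler--Ricci flow constructed in OpenAI's recent preprint on Yau's uniformization conjecture.
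\end{abstract}

\section{Introduction}

Throughout this paper $(M,g)$ is a connected complete noncompact K\"ahler manifold of complex dimension $n$ with positive holomorphic bisectional curvature. The curvature may be unbounded. Fix $o\in M$. Let $d$ be the distance from $o$, let $B(r)$ be the ball of radius $r$ about $o$, and let $V(r)$ be its volume. With $R$ the scalar curvature, put
$$k(r)=\frac1{V(r)}\int_{B(r)}R\,dV,\qquad \rho(r)=1+\int_0^r s\,k(s)\,ds .$$
Positive constants $c,C$ may depend on $(M,g,o)$, and $a\asymp b$ means $cb\le a\le Cb$.

Chen and Zhu \cite{CZ} proved that $V(r)\ge cr^n$ and $k(r)\le C/r$ for $r\ge1$. They also studied Yau's prediction that maximal volume growth, $V(r)\ge cr^{2n}$, forces quadratic curvature decay. That case is now well understood. By work of Ni \cite{Ni}, Ni--Tam \cite{NT} and Liu \cite{L2,L3}, maximal volume growth is equivalent to $k(r)\le Cr^{-2}$, and also to the existence of a nonconstant holomorphic function of polynomial growth; see \cite{YS} for refinements. Liu \cite{L4} showed that $n$ such functions then map $M$ biholomorphically onto $\C^n$.

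Without a volume assumption, Datar, Pingali and Seshadri \cite{DPS1} uniformized surfaces of positive sectional curvature, and the preprint \cite{OAI} proves Yau's conjecture that $M$ is always biholomorphic to $\C^n$. This statement does not say how the complex coordinates are related to the metric. Our first result supplies the relation.

\begin{Main}\label{T1}
There is a biholomorphism $z:M\to\C^n$ such that
$$c\,\rho(d(x))\le\log(2+|z(x)|^2)\le C\rho(d(x))\qquad\mbox{for all }x\in M.$$
The holomorphic functions $f$ with $\log|f|\le C_f\,\rho(d)$ form the polynomial ring $\C[z_1,\dots,z_n]$, and $z$ is unique up to a polynomial automorphism of $\C^n$.
\end{Main}

Thus the metric determines an algebraic structure on $M$, and it is the standard one of affine space. By the estimate of Chen and Zhu, the coordinates grow at most exponentially.

We next turn to curvature integrals. Following a problem of Yau on the Cohn-Vossen inequality, Yang \cite{Ya} asked whether
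$$I_j(r)=\int_{B(r)}\Ric^j\wedge\omega^{n-j}$$
is $O(r^{2n-2j})$ for $1\le j\le n$. Liu \cite{L5} studied this under maximal volume growth. The case $j=1$ follows from \cite{Pet} when the sectional curvature is nonnegative. The case $j=n$ was recently settled for positive bisectional curvature in \cite{DPS2}. If only the Ricci curvature is positive, the estimate fails for $3\le j\le n$ \cite{LZ}. We prove it in all degrees, in a stronger and two-sided form.

\begin{Main}\label{T2}
For $0\le j\le n$ and $r\ge2$,
$$c\Big(\frac{r^2}{\rho(r)}\Big)^{n-j}\le I_j(r)\le C\Big(\frac{r^2\log r}{\rho(r)}\Big)^{n-j}.$$
Moreover $\rho(r)\ge c\log r$, so that $I_j(r)\le Cr^{2n-2j}$. If the volume growth is not maximal, then $I_j(r)=o(r^{2n-2j})$ for $j<n$.
\end{Main}

The last result extends the relation between volume and curvature to all non-maximal growth rates. It says that $k(r)$ behaves like $V(r)^{-1/n}$.

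\begin{Main}\label{T3}
For $r\ge2$ we have $c(\log r)^{1-n}\le k(r)V(r)^{1/n}\le C\log r$. If $n\le\alpha<2n$, then for $r\to\infty$:

{\rm(a)} $V(r)\ge cr^\alpha$ for some $c$ if and only if $k(r)\le Cr^{-\alpha/n}$ for some $C$.

{\rm(b)} $V(r)\asymp r^\alpha$ if and only if $k(r)\asymp r^{-\alpha/n}$. In this case $\log|z|\asymp d^{\,2-\alpha/n}$ and $I_j(r)\asymp V(r)^{1-j/n}$ for all $j$.
\end{Main}

In particular, the volume growth is minimal exactly when the average curvature decay is linear. We do not know whether the logarithms in the first assertion can be removed when $V$ grows irregularly.

All three theorems depend on the preprint \cite{OAI}, through Theorem \ref{flow} below and in no other way. The use of the volume loss at $o$ as a clock, the contraction of the flow in all directions, and the selection of times with pinched Ricci curvature also appear there; we prove the versions that we need. Soliton limits of the flow go back to Cao \cite{C2} and were applied to uniformization by Chau and Tam \cite{CT}. The idea of letting a holomorphic vector field act on finite dimensional spaces of functions is Liu's \cite{L4}. The new point is to measure growth against the volume clock. On this scale the function spaces are finite dimensional. When $M$ collapses, powers of the distance are also negligible, and this lets us turn an approximate steady soliton field into a global field that preserves degrees.

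The paper has seven sections. Section 2 collects estimates for the flow, and Section 3 constructs the vector field. The coordinates are found in Section 4, and their growth in space is determined in Section 5. The three theorems are proved in Section 6. Section 7 contains examples.

\section{Basic Estimates for the Flow}

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}$ and $R=g^{\alpha\bar\beta}R_{\alpha\bar\beta}$, and abbreviate plurisubharmonic to psh. On complete manifolds with $\Ric\ge0$ we freely use volume comparison, the Cheng--Yau gradient estimate, the Li--Schoen mean value inequality and the Li--Yau heat kernel bounds (see \cite{Li}). The following statement combines Theorems 1.1 and 3.1 of \cite{OAI} with the Harnack inequality and completeness proved there (see the summary in its Section 1.2).

\begin{Theorem}[\cite{OAI}]\label{flow}
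$M$ is Stein, and there is a smooth solution $g_t$, $0\le t<\infty$, of the K\"ahler--Ricci flow $\partial_tg_t=-\Ric(g_t)$, $g_0=g$, with the following properties.

{\rm(i)} Each $g_t$ is complete and has nonnegative bisectional curvature.

{\rm(ii)} Cao's inequality \cite{C1} holds: for $t>0$ and all $(1,0)$-vectors $X$,
\begin{equation}\label{har}
\begin{split}
\partial_tR_{\alpha\bar\beta}+R_{\alpha\bar\gamma}R_{\gamma\bar\beta}
&+\nabla_XR_{\alpha\bar\beta}+\nabla_{\bar X}R_{\alpha\bar\beta}\\
&+R_{\alpha\bar\beta X\bar X}+t^{-1}R_{\alpha\bar\beta}\ge0 .
\end{split}
\end{equation}

{\rm(iii)} At the point $o$, $\log(\det g/\det g_t)\le C(1+t)$.
\end{Theorem}

A subscript $t$ refers to $g_t$, and $B_t(r)=B_t(o,r)$. These balls increase with $t$. Let $\lambda(x,t)$ be the least eigenvalue of $\Ric(g_t)$ at $x$, and set
$$F_t=\log\frac{\det g}{\det g_t}=\int_0^tR(\cdot,s)\,ds,\qquad S(t)=F_t(o),$$
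$$q(t)=tR(o,t)=tS'(t),\qquad \mu(t)=t\lambda(o,t).$$
The trace of (\ref{har}) is
\begin{equation}\label{tr}
\partial_tR+2\,\mathrm{Re}\,\partial R(X)+\Ric(X,\bar X)+R/t\ge0 .
\end{equation}

\begin{Lemma}\label{H}
For $0<t<t'$ and $x,y\in M$,
$$t'\lambda(y,t')\ge t\lambda(x,t)\exp\big(-d_t(x,y)^2/(t'-t)\big),$$
and the same holds with $R$ in place of $\lambda$.
\end{Lemma}
\begin{pf}
Parametrize a minimal $g_t$-geodesic from $x$ to $y$ by $s\in[t,t']$, and let $X$ be the $(1,0)$-part of its velocity. Transport vectors along it by $Dv/ds=\frac12\Ric(v)$, using the connection of $g_s$. This preserves inner products. Since $R_{v\bar vX\bar X}\le|X|_s^2\Ric(v,\bar v)$ and $|X|_s\le|X|_t$, (\ref{har}) gives
$$\frac d{ds}\big(s\Ric(v,\bar v)\big)\ge-|X|_t^2\,s\Ric(v,\bar v).$$
Now integrate.
\end{pf}

Hence $tR(x,t)$, $q$ and $\mu$ are positive and nondecreasing in $t$. As $q(t)\log2\le S(2t)$, we have for $t\ge1$
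\begin{equation}\label{basic}
c\le\mu(t)\le q(t)\le Ct,\qquad S(t)\ge c\log t .
\end{equation}
Lemma \ref{H} then gives, for $s\ge t\ge1$,
\begin{equation}\label{near}
R(\cdot,s)\le C\quad\mbox{and}\quad g_s\le C(t/s)^cg_t\qquad\mbox{on }B_t(2\sqrt t).
\end{equation}
Note also that $R$ controls the full curvature tensor. Since $tR$ is monotone, a bound for $R$ on a ball at one time bounds the curvature there at nearby earlier times. By Shi's local estimates \cite{Sh} it bounds all derivatives of the curvature on a smaller ball.

\begin{Lemma}\label{dist}
Let $t\ge1$.

{\rm(a)} If $\delta>0$ and $x\in B_t(\sqrt\delta)$, then
$$d(x)\le d_t(o,x)+C\big(\sqrt{t\,q(t+\delta)}+t/\sqrt\delta\big).$$
In particular $B_t(L)\subset B(C_Lt)$ for every $L$.

{\rm(b)} $\omega-\omega_{5t}\ge c\,\omega$ on $B\big(c\sqrt{t\mu(t)}\big)$.
\end{Lemma}
\begin{pf}
(a) For $s\le t$ the $g_s$-balls of radius $\sqrt\delta$ about $o$ and $x$ lie in $B_t(2\sqrt\delta)$. There $sR(\cdot,s)\le Q:=e^4q(t+\delta)$. Apply the distance estimate \cite[Lemma 8.3(b)]{Per} with radius $\min(\sqrt\delta,\sqrt{s/Q})$. It gives $\frac d{ds}d_s(o,x)\ge-C(\sqrt{Q/s}+1/\sqrt\delta)$, which we integrate over $[0,t]$.

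(b) Put $\delta=t/(1+\mu(t))$ and let $s\in[t,3t]$. On $B_s(\sqrt\delta)$, Lemma \ref{H} gives $s'\lambda(\cdot,s')\ge\mu(t)/e$ for $s'\ge s+\delta$. Since $\mu(t)\delta/t\ge c$, we get $g_{s+2\delta}\le(1-c)g_s$ on this ball. Apply this to the initial piece of a minimal geodesic from $o$. It shows that a point outside $B_s(\sqrt\delta)$ comes closer to $o$ by $c\sqrt\delta$ during $[s,s+2\delta]$. After $\lfloor t/\delta\rfloor$ steps we have $B(c\sqrt{t\mu(t)})\subset B_{3t}(\sqrt\delta)$. One more step proves (b).
\end{pf}

The next lemma is the main use of strict positivity. It says that all directions contract at comparable exponential rates.

\begin{Lemma}\label{contr}
There is $\kappa\in(0,1]$ such that $g_t\le Ce^{-\kappa S(t)}g$ on $B(1)$ for all $t$. Moreover, for $0<t_0<t$,
\begin{equation}\label{mu}
\mu(t)\log(t/t_0)\ge\kappa S(t)-S(t_0)-C .
\end{equation}
\end{Lemma}
\begin{pf}
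Let $x\in B(1)$ and $t\ge2$. By (\ref{near}), the curvature of $g_t$ and its derivatives are bounded on a ball of fixed radius about $x$. Apply the coordinate lemma of Tian and Yau \cite{TY} to the pullback of $g_t$ by $\exp_x$. We obtain a holomorphic map $\Phi$ from the ball of radius 2 in $\C^n$ to $M$ with $\Phi(0)=x$ and $cg_E\le\Phi^*g_t\le Cg_E$, where $g_E$ is the Euclidean metric. Choose a function $\gamma\le0$ supported in $B(2)$ with
$$dd^c\gamma\ge-C\omega,\qquad \gamma=\log d_0(x,\cdot)^2+O(1)\ \mbox{ near }x .$$
All these constants can be taken independent of $x$ and $t$.

Let $\xi$ be a unit vector and $\eta$ a constant unit $(1,0)$-form on $\C^n$. The function $v=\log|\eta|^2_{\Phi^*g}$ is psh, and $v\le C$ because $g\ge g_t$. Positivity of the curvature gives $dd^cv\ge c\,\Phi^*\omega$ on $\Phi^{-1}(B(2))$. So $v+\ep\gamma\circ\Phi$ is psh for a fixed $\ep>0$. The function
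$$\zeta\mapsto(v+\ep\gamma\circ\Phi)(\zeta\xi)-\ep\log|\zeta|^2$$
is therefore subharmonic on the punctured disc. It is bounded near $0$ and at most $C$ for $|\zeta|=1$. By the maximum principle,
$$\log|\eta|^2_{\Phi^*g}+\ep\log|\xi|^2_{\Phi^*g}\le C\qquad\mbox{at }0 .$$
Let $a_1\le\dots\le a_n$ be the eigenvalues of $g$ with respect to $g_t$ at $x$. We have shown that $a_1\ge ca_n^\ep\ge ce^{\ep F_t(x)/n}$. Lemma \ref{H} gives $R(x,s+1)\ge cR(o,s)$ for $s\ge1$, so $F_t(x)\ge cS(t)-C$. This proves the first assertion.

For a covector $\eta$ at $o$ put $y=|\eta|_s^2$, and let primes denote derivatives in $\log s$. By (\ref{har}) with $X=0$, $y''\ge s^2|\Ric(\eta)|^2\ge(y')^2/y$. So $\log y$ is convex in $\log s$. Choose $\eta$ with $y'/y=\mu(t)$ at $s=t$. Then
$$ce^{\kappa S(t)}|\eta|_0^2\le|\eta|_t^2\le(t/t_0)^{\mu(t)}|\eta|_{t_0}^2\le(t/t_0)^{\mu(t)}e^{S(t_0)}|\eta|_0^2,$$
which is (\ref{mu}).
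\end{pf}

From now on we distinguish two cases.

\smallskip
{\it Case I}: $q$ is bounded. Then $S(t)\asymp\log t$ for large $t$.

{\it Case II}: $q(t)\to\infty$. Then $S(t)/\log t\to\infty$.

\section{The Ricci Potential and a Holomorphic Vector Field}

We begin with a preferred potential for the Ricci form, which exists in both cases.

\begin{Lemma}\label{pot}
The integral $u_t(x)=\int_t^\infty(R(o,s)-R(x,s))\,ds$ converges and defines a smooth function with
$$dd^cu_t=\Ric(g_t),\qquad u_t=u_0+F_t-S(t),\qquad u_t(o)=0 .$$
For $t\ge1$ we have $|\partial u_t|_t\le C$ on $B_t(\sqrt t)$. Hence, if $T\le t$ and $L\le\sqrt t$,
\begin{equation}\label{ub}
|u_t|\le CL\quad\mbox{and}\quad u_T\le S(t)+CL\qquad\mbox{on }B_t(L).
\end{equation}
\end{Lemma}
\begin{pf}
Let $v$ be a $(1,0)$-vector at $x$. Taking for $X$ the multiples of $v$ in (\ref{tr}) gives $|\partial R(v)|^2\le\Ric(v,\bar v)\,s^{-1}\partial_s(sR)$. Since $\int_a^b\Ric(v,\bar v)\,ds\le|v|_a^2$, the Cauchy--Schwarz inequality yields
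\begin{equation}\label{cs}
\int_a^b|\partial R(v)|\,ds\le|v|_a\Big(\frac baR(x,b)-R(x,a)\Big)^{1/2}.
\end{equation}
For $x\in B_t(\sqrt t)$, sum this over the intervals $[2^it,2^{i+1}t]$ and use (\ref{near}). We get $\int_t^\infty|\partial R(v)|\,ds\le C|v|_t$. This proves the gradient bound. It also proves convergence in $C^1_{loc}$, because $g_t\to0$ locally uniformly.

The integral over $[t,t']$ has complex Hessian $\Ric(g_t)-\Ric(g_{t'})$, and $\Ric(g_{t'})\to0$ locally uniformly by (\ref{near}). So $dd^cu_t=\Ric(g_t)$ as currents, and $u_t$ is smooth. Finally, $u_T\le u_t+S(t)$ because $F_T\le F_t$.
\end{pf}

For the rest of this section we assume Case II.

\begin{Lemma}\label{times}
There are intervals $[a_i,b_i]$ with $a_i\to\infty$ such that, with $\delta_i=a_i/q(a_i)$,
$$\mu(a_i-\delta_i)\ge c\,q(b_i),\qquad \frac{q(b_i)}{q(a_i)}\to1,\qquad\frac{S(b_i)-S(a_i)}{\log b_i}\to\infty .$$
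\end{Lemma}
\begin{pf}
Let $\theta=\kappa/2$, define $t_i$ by $S(t_i)=\theta^{-i}$, and put $q_i=q(t_i)$. Then
$$\log(t_i/t_{i-1})\le\theta^{-i}/q_{i-1}.$$
If $q_{i+1}>\theta^{-3}q_{i-1}$ for all large $i$, the right side is summable and $t_i$ is bounded, which is absurd. So $q_{i+1}\le\theta^{-3}q_{i-1}$ for infinitely many $i$. For large such $i$, (\ref{mu}) gives
$$\mu(t_i)\ge(\theta^{1-i}-C)\,\theta^iq_{i-1}\ge c\,q_{i+1}.$$
Divide $[t_i,t_{i+1}]$ into $N=\lfloor(S(t_{i+1})/\log t_{i+1})^{1/2}\rfloor$ intervals with equal increments of $S$. Here $N\to\infty$, and each increment is at least $(1-\theta)N\log t_{i+1}$. On one of the last $N-1$ intervals, $q$ grows by a factor at most $\theta^{-3/(N-1)}$. Call this interval $[a_i,b_i]$. For large $i$ we have $S(a_i)-S(a_i-\delta_i)\le2$, so $a_i-\delta_i\ge t_i$.
\end{pf}

We drop the index $i$ and set $\tilde g=g_a/\delta$ and $u=u_a$. Let $\tilde d$ be the $\tilde g$-distance from $o$ and $\tilde B(L)$ the corresponding ball. The scalar curvature $\tilde R$ equals $1$ at $o$. We write $\nabla\nabla u$ for the $(2,0)$-part of the Hessian. The next lemma says that $(\tilde g,u)$ is almost a steady soliton.

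\begin{Lemma}\label{sol}
Fix $L\ge2$. For large $i$ the following hold on $\tilde B(L)$, with respect to $\tilde g$.

{\rm(a)} The curvature, $du$ and all their derivatives are bounded, $|\partial u|\le2$, and $\Ric\ge c_L\tilde g$.

{\rm(b)} $\nabla\nabla u$ tends to zero uniformly with all derivatives as $i\to\infty$.

{\rm(c)} $u\ge c\tilde d-C$, with $c,C$ independent of $L$. Moreover $u$ has a critical point $p_0$ with $\tilde d(p_0)\to0$, at which the injectivity radius is at least $c$.
\end{Lemma}
\begin{pf}
We first show that $P=\tilde R+|\partial u|^2_{\tilde g}$ satisfies
\begin{equation}\label{P}
P\le1+o(1)\qquad\mbox{on }\tilde B(L).
\end{equation}
Put $m=\sqrt{ab}$. By Lemma \ref{times}, $\mu(a)\log(m/a)\ge c(S(b)-S(a))$, and this is much larger than $\log b$. Similarly $b-m\ge\frac a2\log(b/a)\to\infty$, since $q(b)\le Ca$. On $\tilde B(L)$, Lemma \ref{H} gives $s\lambda(\cdot,s)\ge\mu(a)/e$ for $s\ge a+L^2\delta$. Hence, for large $i$,
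$$g_m\le C_L(a/m)^{\mu(a)/e}g_a\le b^{-3}g_a\qquad\mbox{on }\tilde B(L).$$
For $x\in\tilde B(L)$ it follows that $d_m(o,x)\to0$. By Lemma \ref{H} again,
$$mR(x,m)\le(1+o(1))\,q(b)=(1+o(1))\,a/\delta .$$
Now $\partial u_a(v)=\partial u_m(v)-\int_a^m\partial R(v)\,ds$, and $|\partial u_m(v)|\le Cb^{-3/2}|v|_a$ by Lemma \ref{pot}. Thus (\ref{cs}) gives $|\partial u|_{\tilde g}\le(1+o(1)-\tilde R)^{1/2}+o(1)$, which proves (\ref{P}).

Since $L$ is arbitrary, (\ref{P}) and Shi's estimates bound the curvature and its derivatives. Elliptic estimates for $\Delta u=\tilde R$, pulled back by exponential maps, bound the derivatives of $du$. The curvature bound also gives $g_{a-\delta}\le Cg_a$ on $\tilde B(L)$. So Lemma \ref{H}, applied from time $a-\delta$ to time $a$, gives $\Ric\ge c_L\tilde g$. This proves (a).

For (b), the Bochner formula and $\partial_tR=\Delta R+|\Ric|^2$ give, at any time $t$,
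$$\Delta(R+|\partial u_t|^2)=|\nabla\nabla u_t|^2+\partial_tR+2\,\mathrm{Re}\,\partial R(X)+\Ric(X,\bar X),$$
where $X=\nabla^{1,0}u_t$. By (\ref{tr}) and rescaling,
$$\Delta_{\tilde g}P\ge|\nabla\nabla u|^2-\tilde R/q(a),\qquad q(a)\to\infty .$$
Suppose $P(y_i)\to1$ at points $y_i\in\tilde B(L)$. Pull everything back by $\exp_{y_i}$ to a ball of fixed small radius. Every subsequential limit satisfies $P\le1$, $P(0)=1$ and $\Delta P\ge|\nabla\nabla u|^2$. By the strong maximum principle, $P\equiv1$ and $\nabla\nabla u\equiv0$ in the limit. Since $P(o)\ge1$, we may start at $o$, and a bounded number of such steps reaches any point of $\tilde B(L)$. This proves (b).

The real Hessian of $u$ is therefore at least $c$ on $\tilde B(1)$ and at least $-o(1)$ on $\tilde B(L)$. Also $du(o)\to0$ by (\ref{P}). Integration along geodesics gives the lower bound in (c), and shows that $u$ attains its minimum over $\tilde B(1)$ at a point $p_0$ with $\tilde d(p_0)\to0$. There is no geodesic loop at $p_0$ inside $\tilde B(1)$, as $u$ would increase strictly along it. Together with the curvature bound, this bounds the injectivity radius.
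\end{pf}

For $0<\ep<1$ put $h(s)=\frac\ep3(2s+\sqrt{1+s^2})$. Then
\begin{equation}\label{h}
h'\ge\frac\ep3,\qquad h''=\frac\ep3(1+s^2)^{-3/2},\qquad \ep s\le h(s)\le\ep\max\Big(s,\frac s3\Big)+1 .
\end{equation}

\begin{Proposition}\label{field}
In Case II, for every $\ep\in(0,1)$ there are a time $T\ge1$, a holomorphic function $f_0\not\equiv0$ and a holomorphic vector field $Z$ on $M$ such that
$$\int_M(|f_0|^2+|Z|_T^2)\,e^{-h(u_T)}dV_T<\infty,$$
and $Z$ has a zero $p$ at which all its eigenvalues have positive real part.
\end{Proposition}
\begin{pf}
We work with $\tilde g$ and take $T=a_i$. Consider the section $W=(1,\nabla^{1,0}u)$ of $E=\mathcal O\oplus T^{1,0}M$. It satisfies $|\bar\partial W|=|\nabla\nabla u|$. Given a large number $A$, let $\chi$ be a smooth function equal to $1$ on $(-\infty,A]$ and to $0$ on $[A+1,\infty)$, with $|\chi'|\le2$. By Lemma \ref{sol}(c) we may take $L=CA$ so that $u>A+1$ near $\partial\tilde B(L)$. Let $W_0=\chi(u)W$ on $\tilde B(L)$, extended by zero.

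By the Demailly--Skoda theorem, $E\otimes K_M^{-1}$ is Nakano semipositive. The weight $h(u)$ is strictly psh, with
$$dd^ch(u)\ge\frac\ep3\Ric+h''(u)\sqrt{-1}\,\partial u\wedge\bar\partial u .$$
H\"ormander's theorem on complete K\"ahler manifolds (see \cite{De} for both results) gives $\sigma$ with $\bar\partial\sigma=\bar\partial W_0$ and
$$\int|\sigma|^2e^{-h(u)}\le\int|\bar\partial W_0|^2_{dd^ch(u)}\,e^{-h(u)}\le C\ep^{-1}A^{2n+3}e^{-\ep A}+o(1).$$
Here the term $\chi'(u)\bar\partial u\otimes W$ is estimated by $|\bar\partial u|^2_{dd^ch(u)}\le1/h''(u)$ and the volume bound $CL^{2n}$. The term $\chi(u)\bar\partial W$ contributes $o(1)$ as $i\to\infty$, by Lemma \ref{sol}(a) and (b).

Choose first $A$ and then $i$ large. By Lemma \ref{sol} and elliptic estimates, $\sigma$ is as small as we wish in $C^1$ on a ball of fixed radius about $p_0$. Put $(f_0,Z)=W_0-\sigma$. Then $f_0(p_0)\ne0$. The field $\nabla^{1,0}u$ vanishes at $p_0$, and its derivative there is close to the Hermitian endomorphism $\Ric\ge c$. So $Z$ has a nearby zero $p$ at which its derivative is also close to $\Ric$.
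\end{pf}

\section{Holomorphic Functions of Finite Degree}

For $v:M\to[-\infty,\infty)$ and for a holomorphic function $f$, define
$$\Lambda(v)=\sup_{L}\,\limsup_{t\to\infty}\frac1{S(t)}\sup_{B_t(L)}v,\qquad\deg f=\Lambda(\log|f|^2).$$
Let $\A_e$ be the vector space of holomorphic functions of degree at most $e$. Since $\deg(f_1f_2)\le\deg f_1+\deg f_2$, the union $\A$ of these spaces is a ring.

\begin{Lemma}\label{deg}
Let $T\ge0$ and let $f\not\equiv0$ be holomorphic.

{\rm(a)} $\Lambda(u_T)\le1$ and $\Lambda(\log|df|_T^2)\le\deg f$.

{\rm(b)} If $\int|f|^2e^{-v}dV_T<\infty$, then $\deg f\le\Lambda(v)+C$. In Case II, $\deg f\le\Lambda(v)$.

{\rm(c)} $\deg f\ge\kappa\,\mathrm{ord}_of$. Hence $\dim\A_e\le C(1+e)^n$ for $e\ge0$, and functions of degree less than $\kappa$ are constant.

{\rm(d)} $\A$ separates points and contains local coordinates at every point.
\end{Lemma}
\begin{pf}
If $t\ge T$ and $x\in B_t(L)$, then $B_T(x,1)\subset B_t(L+1)$. So (a) follows from (\ref{ub}) and the gradient estimate on $B_T(x,1)$. By Lemma \ref{dist}(a) and volume comparison, this ball has $g_T$-volume at least $c_{L,T}\,t^{-2n}$. The mean value inequality gives
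$$\log|f(x)|^2\le\sup_{B_t(L+1)}v+2n\log t+O(1),$$
which proves (b).

By Lemma \ref{contr}, $B(1)\subset B_t(Ce^{-\kappa S(t)/2})$. If $f$ vanishes to order $l$ at $o$, Liu's three circle theorem \cite{L1} for $g_t$ gives $\sup_{B_t(r)}|f|\le r^l\sup_{B_t(1)}|f|$ for $r\le1$. Hence
$$\sup_{B_t(1)}|f|^2\ge c^le^{\kappa lS(t)}\sup_{B(1)}|f|^2,$$
and (c) follows.

Finally, $u_0$ is strictly psh. Apply H\"ormander's theorem with weight a large multiple $Nu_0$ plus cut-off logarithmic poles. It gives holomorphic functions in $L^2(e^{-Nu_0}dV)$ with prescribed $1$-jets at two given points. They belong to $\A$ by (a) and (b).
\end{pf}

\begin{Theorem}\label{ring}
There are $z_1,\dots,z_n$ with $\A=\C[z_1,\dots,z_n]$, and $z=(z_1,\dots,z_n)$ is an open embedding of $M$ in $\C^n$. In Case I the volume growth is maximal.
\end{Theorem}
\begin{pf}
{\it Case I.} By (\ref{near}) and Lemma \ref{dist}(a), we have $B(t^c)\subset B_t(1)$ and $B_t(L)\subset B(C_Lt)$ for large $t$. So $\A$ is the ring of holomorphic functions of polynomial growth. It contains nonconstant functions, so the volume growth is maximal by \cite{L2}. By \cite{L4} there is then a biholomorphism $z:M\to\C^n$ with components in $\A$. The dimension bound in Lemma \ref{deg}(c) shows that every $f\in\A$ is algebraic over $\C(z_1,\dots,z_n)$. An entire algebraic function is a polynomial.

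{\it Case II.} For $e\ge0$ let $\mathcal V_e$ be the space of holomorphic vector fields $Z$ such that $\deg Zf\le\deg f+e$ for all $f\in\A$. A holomorphic vector field is determined by its action on $n$ elements of $\A$ that are coordinates at $o$. So $\mathcal V_e$ is finite dimensional. Since $\bigcap_{e>0}\mathcal V_e=\mathcal V_0$, there is $\ep\in(0,\kappa)$ with
$$\mathcal V_\ep=\mathcal V_0 .$$
Apply Proposition \ref{field} with this $\ep$. For nonconstant $f\in\A$, use Lemma \ref{deg}(b) for $Zf$ with $v=h(u_T)+\log|df|_T^2$. It gives $\deg Zf\le\deg f+\ep$. Therefore $Z\in\mathcal V_0$, that is, $Z$ preserves every $\A_e$. In the same way $\deg f_0\le\ep<\kappa$, so $f_0$ is a nonzero constant. We record for later use that
\begin{equation}\label{int}
\int_Me^{-h(u_T)}dV_T<\infty .
\end{equation}

As each $\A_e$ is finite dimensional, every $Z$-invariant subspace of $\A$ is the direct sum of its generalized eigenspaces. Apply this to the functions vanishing at $p$. By Lemma \ref{deg}(d), we obtain generalized eigenfunctions $z_1,\dots,z_n$ that are local coordinates centered at $p$. Their eigenvalues are those of $Z$ at $p$, so their real parts are at least some $c_0>0$. Monomials in $z$ are again generalized eigenfunctions.

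Let $f\in\A$ be a generalized eigenfunction with eigenvalue $\nu$. Choose a positive integer $l>\mathrm{Re}\,\nu/c_0$, and let $Q(z)$ be the Taylor polynomial of $f$ at $p$ of degree $l$. Let $Q_\nu$ be the sum of its terms with eigenvalue $\nu$. The functions in $\A$ vanishing to order greater than $l$ at $p$ form an invariant subspace. It contains $f-Q$, and hence also the component $f-Q_\nu$. If this component were nonzero, its leading term would be a generalized eigenvector with eigenvalue $\nu$ in $\mathrm{Sym}^{l'}T_p^*M$ for some $l'>l$. But all eigenvalues on that space have real part at least $c_0l'$. Hence $f=Q_\nu(z)$.

Thus $\A=\C[z_1,\dots,z_n]$. By Lemma \ref{deg}(d), $z$ is an injective immersion.
\end{pf}

Translate $z$ so that $z(o)=0$, and identify $M$ with its image, a pseudoconvex domain. Put
$$\phi=\log(2+|z|^2),\qquad dz=dz_1\wedge\dots\wedge dz_n,$$
and let $dV_E$ be Lebesgue measure.

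\begin{Lemma}\label{BW}
{\rm(a)} The function $\log|dz|_t^2-u_t-S(t)$ is a constant independent of $t$. Thus $dV_E=c\,e^{u_t+S(t)}dV_t$.

{\rm(b)} For every $e$ there is $D$ such that every psh function $v$ on $M$ with $\Lambda(v)\le e$ satisfies $v\le\sup_{B(1)}v+D\phi$. In particular, $u_t\le C\phi$ for all $t\ge0$.
\end{Lemma}
\begin{pf}
(a) The function equals $\psi=\log|dz|_0^2-u_0$, which is pluriharmonic. The gradient estimate for the $z_i$ in the metric $g_t$, together with (\ref{ub}), gives $\psi\le CS(t)$ on $B_t(2)$ for large $t$. The gradient estimate for $\psi$ then gives $|d\psi|_t\le CS(t)$ on $B_t(1)$. By Lemma \ref{contr}, $|d\psi|_0\le CS(t)e^{-\kappa S(t)/2}$ on $B(1)$. Letting $t\to\infty$ shows that $\psi$ is constant on $B(1)$, hence on $M$.

(b) Let $v(x)>-\infty$. We use the Ohsawa--Takegoshi theorem for a point in a pseudoconvex domain, with the weight $(1+|z-z(x)|^2)^{-n-1}$ (see \cite{Oh}). It gives a holomorphic function $f$ on $M$ with
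$$|f(x)|^2=e^{v(x)},\qquad\int_M|f|^2e^{-v-(n+1)\phi}dV_E\le Ce^{(n+1)\phi(x)} .$$
By (a) and (\ref{ub}), for large $t$ the density $dV_E/dV_t$ varies on $B_t(L+1)$ by a factor depending only on $L$. The mean value inequality for $g_t$ and the inclusion $B(1)\subset B_t(1)$ therefore give
$$\sup_{B_t(L)}|f|^2\le C_L\int_{B_t(L+1)}|f|^2dV_E .$$
Hence $\deg f\le e+(n+1)\Lambda(\phi)$, so $f$ lies in a fixed finite dimensional space of polynomials. On this space $|f|^2\le Ce^{D'\phi}\int_{B(1)}|f|^2dV_E$ for some $D'$. Evaluating at $x$ proves the estimate. It applies to $u_t$ because $\Lambda(u_t)\le1$ and $u_t\le C$ on $B(1)$.
\end{pf}

\begin{Proposition}\label{onto}
The map $z$ is onto $\C^n$. There is $c_1>0$ such that, for large $t$,
\begin{equation}\label{incl}
\{\log|z|^2\le c_1S(t)\}\subset B_t(1).
\end{equation}
\end{Proposition}
\begin{pf}
Let $\eta_i$ be the wedge product of the $dz_l$ with $l\ne i$. For fixed $t$, the function $v=\log|\eta_i|_t^2-S(t)$ is psh, and $\Lambda(v)\le\sum_l\deg z_l$. By Lemma \ref{BW}(a),
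$$v=\log|\partial/\partial z_i|_t^2+u_t+\mbox{const}.$$
So $v\le C-\kappa S(t)$ on $B(1)$, by Lemma \ref{contr}. Lemma \ref{BW}(b) and (\ref{ub}) now give
$$g_t\le Ce^{D\phi-\kappa S(t)}g_E\qquad\mbox{on }B_t(1),$$
with $C$ and $D$ independent of $t$. Take $c_1=\kappa/(2D+2)$, and follow a straight segment from $0$ in the Euclidean ball $\{\log|z|^2\le c_1S(t)\}$. As long as it stays in $B_t(1)$, its $g_t$-length is at most $Ce^{-\kappa S(t)/4}<1/2$. The closure of $B_t(1/2)$ in $M$ is compact, so the segment never leaves $B_t(1)$. These Euclidean balls exhaust $\C^n$.
\end{pf}

\section{Growth of the Coordinates in Space}

We now pass from the clock $S$ to the distance of the initial metric. Let $H_s=e^{s\Delta}$ be the heat semigroup of $g$, and put
$$Y(r)=\sup_{B(r)}\phi,\qquad J(r)=\int_0^{r^2}(H_sR)(o)\,ds .$$
The function $u_0$ is subharmonic, and $u_0\le C(1+d^2)$ by (\ref{ub}). By the Gaussian bounds and the usual cut-off argument, $H_s|u_0|$ is finite and
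\begin{equation}\label{heat}
H_su_0=u_0+\int_0^sH_{s'}R\,ds' .
\end{equation}
In particular $H_su_0\ge u_0$ and $(H_{r^2}u_0)(o)=J(r)$.

\begin{Lemma}\label{up}
For $r,t\ge1$ we have $J(r)+Y(r)\le C(S(t)+r^2/t)$.
\end{Lemma}
\begin{pf}
Let $\bar F_t=t^{-1}\int_0^tF_s\,ds\ge0$. Then $dd^c\bar F_t=(\omega-\omega_t)/t-\Ric$, so $\Delta\bar F_t\le n/t-R$. Thus $\bar F_t+ns/t$ is a nonnegative supersolution of $(\partial_s-\Delta)w=R$. Comparison with the minimal solution gives
\begin{equation}\label{Fbar}
(H_{r^2}\bar F_t)(o)+J(r)\le S(t)+nr^2/t .
\end{equation}
It remains to estimate $Y$. In Case I, $Y(r)\le C\log(2+r)$, and the claim follows from (\ref{basic}).

In Case II, take $\ep$ and $T$ as in (\ref{int}). The function $\psi=h(u_T)+u_T$ is psh on $\C^n$. By Lemma \ref{BW} and (\ref{int}), $\psi\le C\phi$ and $\int e^{-\psi}dV_E<\infty$. We claim that
$$\int e^{\sigma\phi-\psi}dV_E<\infty\qquad\mbox{for some }\sigma>0 .$$
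Let $\zeta$ be a local equation of the hyperplane at infinity in $\mathbb P^n$. For a large integer $N$, the function $\psi'=\psi+(N+n+1)\log|\zeta|^2$ extends across it as a psh function, and $|\zeta^N|^2e^{-\psi'}$ is locally integrable. By the strong openness theorem of Guan and Zhou \cite{GZ}, $|\zeta^N|^2e^{-p\psi'}$ is locally integrable for some $p>1$. H\"older's inequality and compactness of the hyperplane prove the claim.

The claim says that $w=e^{\sigma\phi-h(u_T)-F_T}$ is integrable with respect to $g$. From $\log w\le w$ and (\ref{h}) we get
$$\sigma\phi\le\ep\max(u_T,u_T/3)+1+F_T+w .$$
Where $u_T<0$, multiply this by $3$. Since $u_T\le u_0+F_T$, we obtain everywhere
$$\sigma\phi\le\ep u_0+4(1+F_T+w).$$
The mean value inequality and the lower Gaussian bound give $Y(r)\le C(H_{r^2}\phi)(o)$. Hence
$$Y(r)\le C\big(1+J(r)+(H_{r^2}F_T)(o)\big).$$
For $t\ge2T$ we have $F_T\le2\bar F_t$, and (\ref{Fbar}) completes the proof. The case $1\le t\le2T$ follows from the case $t=2T$ by enlarging $C$.
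\end{pf}

The opposite estimate comes from a ray.

\begin{Lemma}\label{down}
For all large $r$ and all $t$, $S(t)\le CY(r)+Ct\,Y(r)^2/r^2$.
\end{Lemma}
\begin{pf}
Let $b$ be the Busemann function of a ray from $o$, so that $b\le d$ with equality on the ray. It is psh \cite{Wu}. Hence $\beta(s)=\sup\{b:\log|z|^2\le s\}$ is convex and nonnegative, and $\beta(Y(r))\ge r$. Put $a=r/Y(r)$. If $r\ge2\beta(0)$, convexity gives $\beta(s)\ge as/2$ for $s\ge Y(r)$.

We may assume $c_1S(t)\ge Y(r)$, so that $t$ is large. Write $S=S(t)$. By (\ref{incl}), $B_t(1)$ contains a point with $d\ge caS$. So Lemma \ref{dist}(a) gives $aS\le Ct$ and
$$aS\le C\big(\sqrt{t\,q(t+\delta)}+t/\sqrt\delta\big)\qquad\mbox{for all }\delta\ge1 .$$
Take $\delta=(C't/aS)^2$ with $C'$ large. Then $\delta\ge1$ and $q(t+\delta)\ge ca^2S^2/t$. Define $t^*$ by $S(t^*)=2S$, and put $\vartheta(t)=t/(a^2S(t))$. We obtain
$$\log\frac{t^*}t\le\frac\delta t+\frac S{q(t+\delta)}\le C\vartheta(t).$$
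If $\vartheta(t)$ were smaller than a fixed constant, this would give $\vartheta(t^*)\le\frac34\vartheta(t)$. The times $t,t^*,t^{**},\dots$ would then stay bounded while $S$ doubles at each step, which is impossible. So $\vartheta(t)\ge c$, as required.
\end{pf}

Define $t(r)$ by the equation $tS(t)=r^2$.

\begin{Proposition}\label{YS}
For large $r$ and all $\tau\ge1$,
$$Y(r)\asymp S(t(r)),\qquad t(r)\asymp r^2/Y(r),\qquad Y(\tau r)\le C\tau^2Y(r).$$
Moreover $\phi\asymp Y(d)$ outside a compact set.
\end{Proposition}
\begin{pf}
Let $t=t(r)$. Lemma \ref{up} gives $Y(\tau r)\le C\tau^2S(t)$. Lemma \ref{down} at time $4t$ gives
$$S(t)\le S(4t)\le CY(r)+CY(r)^2/S(t).$$
These prove the first three assertions, and also $q(2t)\le CS(4t)\le CS(t)$. Lemma \ref{dist}(a) with $\delta=t$ now yields $B_t(1)\subset B(Cr)$.

Given $x$ with $|z(x)|$ large, choose $r$ so that $c_1S(t(r))=\log|z(x)|^2$. By (\ref{incl}), $d(x)\le Cr$. Hence $\phi(x)\le Y(d(x))\le CS(t(r))\le C\phi(x)$.
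\end{pf}

\section{Curvature Integrals and Volume Growth}

\begin{Proposition}\label{I}
For $0\le j\le n$ and large $r$,
$$c\,(r^2/Y(r))^{n-j}\le I_j(r)\le C\,(r^2\log r/Y(r))^{n-j}.$$
There is $\ep_0>0$ with the following property. If $\theta\in(0,1)$, $\theta r$ is large and $Y(\theta r)\le\ep_0Y(r)$, then $I_j(r)\le C_\theta\,(r^2/Y(r))^{n-j}$.
\end{Proposition}
\begin{pf}
For the lower bound we use the integration by parts of \cite{CZ}, with $\phi$ in place of a Busemann function. By the complex Hessian comparison theorem \cite{CN}, the function $\chi=\max(1-d^2/r^2,0)$ satisfies $dd^c\chi\ge-Cr^{-2}\omega$ as currents. For a smooth closed positive $(n-1,n-1)$-form $\Theta$ it follows that
$$\frac34\int_{B(r/2)}dd^c\phi\wedge\Theta\le\int(\phi-Y(r))\,dd^c\chi\wedge\Theta\le\frac{CY(r)}{r^2}\int_{B(r)}\omega\wedge\Theta .$$
Using this $n-j$ times, we get
$$0<\int_{B(1)}\Ric^j\wedge(dd^c\phi)^{n-j}\le C\,(Y(r)/r^2)^{n-j}I_j(r).$$

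For the upper bound consider the smooth psh function $v=u_0+s^{-1}\int_0^su_{s'}\,ds'$. By Lemma \ref{BW}(b), $v\le C\phi$ with $C$ independent of $s$. A locally bounded psh function on $\C^n$ with this growth has Monge--Amp\`ere mass at most that of $C\phi$ (see \cite[Section 5.6]{Kl}). Therefore
$$\int_M\Big(\Ric+\frac{\omega-\omega_s}s\Big)^n\le C\qquad\mbox{for all }s>0 .$$
Apply this at time $5s$ and use Lemma \ref{dist}(b). For $s\ge1$ we obtain
$$I_j\big(c\sqrt{s\mu(s)}\big)\le Cs^{n-j}.$$
Let $t=t(r)$ and $s=Ct(1+S(t)/\mu(t))$ with $C$ large. Since $\mu(s)\ge\mu(t)$, the radius on the left is at least $r$. So
$$I_j(r)\le C\Big[\frac{r^2}{Y(r)}\Big(1+\frac{S(t)}{\mu(t)}\Big)\Big]^{n-j}.$$
By (\ref{mu}) with $t_0=1$, $S(t)/\mu(t)\le C\log t\le C\log r$. This proves the upper bound.

Suppose finally that $Y(\theta r)\le\ep_0Y(r)$, and put $t_0=t(\theta r)$. Then $t/t_0\le\theta^{-2}$. If $\ep_0$ is small, Proposition \ref{YS} gives $S(t_0)\le\kappa S(t)/2$. Hence $S(t)/\mu(t)\le C_\theta$ by (\ref{mu}).
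\end{pf}

\begin{Lemma}\label{rho}
For large $r$, $Y(r)\asymp\rho(r)$ and $r^2k(r)\le C\rho(r)$.
\end{Lemma}
\begin{pf}
The Gaussian bounds and volume comparison give
$$c\,k(\sqrt s)\le(H_sR)(o)\le C\sum_{i\ge0}e^{-c4^i}k(2^i\sqrt s),$$
and also $(H_sR)(o)\ge c\,k(r)$ for $r^2/2\le s\le r^2$. Hence
\begin{equation}\label{J}
c\big(\rho(r)+r^2k(r)\big)\le J(r)\le C\sum_{i\ge0}e^{-c4^i}\rho(2^ir).
\end{equation}
Lemma \ref{up} and Proposition \ref{YS} give $J\le CY$. We now prove $J\ge cY$.

Since $u_0\le C\phi$ and $(H_su_0)(o)\ge0$, Proposition \ref{YS} shows that $(H_{Ar^2}|u_0|)(o)\le C_AY(r)$ for each fixed $A$. The gradient bound for the heat kernel then gives $|\nabla H_{r^2}u_0|\le CY(r)/r$ on $B(r)$. By (\ref{heat}), for $0<\theta<1$,
$$\sup_{B(\theta r)}u_0\le J(r)+C\theta Y(r).$$
On the other hand, when $\theta r$ is large, $B(\theta r)$ contains $\{\phi\le cY(\theta r)\}$. As $u_0$ is a nonconstant psh function on $\C^n$, its maximum on Euclidean balls grows at least logarithmically. So
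$$cY(\theta r)\le J(r)+C\theta Y(r).$$
Fix $\theta$ with $C\theta\le c\ep_0/2$. If $Y(\theta r)>\ep_0Y(r)$, we conclude that $J(r)\ge cY(r)$. If not, Proposition \ref{I} gives
$$k(r)=nI_1(r)/I_0(r)\ge cY(r)/r^2,$$
and $J(r)\ge cY(r)$ follows from (\ref{J}).

Thus $J\asymp Y$, and $\rho(2^ir)\le C4^iY(r)$. For a fixed large $i_0$, the terms with $i>i_0$ in (\ref{J}) sum to at most $J(r)/2$. So $Y(2^{i_0}r)\le CY(r)\le C\rho(2^{i_0}r)$. Together with (\ref{J}) this proves the lemma.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T1}]
The map $z$ is a biholomorphism by Theorem \ref{ring} and Proposition \ref{onto}. Proposition \ref{YS} and Lemma \ref{rho} give $\phi\asymp\rho(d)$. By Liouville's theorem, the holomorphic functions with $\log|f|\le C_f\rho(d)$ are exactly the polynomials in $z$. If $z'$ is another biholomorphism with the same two-sided growth, then each of $z,z'$ is polynomial in the other.
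\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
The two-sided estimate follows from Proposition \ref{I} and Lemma \ref{rho}. Since $S(t)\le Ct$ for $t\ge1$, we have $t(r)\ge cr$. So $\rho(r)\asymp S(t(r))\ge c\log r$. If the volume growth is not maximal, we are in Case II by Theorem \ref{ring}, and then $\rho(r)/\log r\to\infty$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T3}]
We have $k(r)\le C\rho(r)/r^2$, and $kV^{1/n}$ is a constant multiple of $I_1I_0^{(1-n)/n}$. So the first assertion follows from Theorem \ref{T2}. Put $\beta=2-\alpha/n>0$.

(a) If $k(r)\le Cr^{\beta-2}$, then $\rho(r)\le Cr^\beta$, and Theorem \ref{T2} gives $V(r)\ge cr^\alpha$. Conversely, let $V(r)\ge cr^\alpha$, and fix $\theta\in(0,1)$ with $\theta^\beta\le\ep_0$. By Proposition \ref{I} with $j=0$, for each large $r$ we have either $Y(r)\le\ep_0^{-1}Y(\theta r)$ or $Y(r)\le C_\theta r^2V(r)^{-1/n}$. Hence
$$\frac{Y(r)}{r^\beta}\le\max\Big(\frac{Y(\theta r)}{(\theta r)^\beta},\,C\Big).$$
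Iteration gives $Y(r)\le Cr^\beta$. So $k(r)\le Cr^{\beta-2}$ by Lemma \ref{rho}.

(b) If $k(r)\asymp r^{\beta-2}$, then $\rho(r)\asymp r^\beta$. If $V(r)\asymp r^\alpha$, the same conclusion follows from (a) and the lower bound in Theorem \ref{T2}. Suppose now that $\rho(r)\asymp r^\beta$. For a fixed small $\theta$, the condition $Y(\theta r)\le\ep_0Y(r)$ then holds for all large $r$. So $I_j(r)\asymp r^{\alpha(n-j)/n}$ by Proposition \ref{I}. The cases $j=0,1$ give $V(r)\asymp r^\alpha$ and $k(r)\asymp r^{-\alpha/n}$. The growth of $z$ is given by Theorem \ref{T1}.
\end{pf}

\section{Examples}

Every exponent in Theorem \ref{T3} occurs. Consider a metric $dd^c\Psi(\tau)$ on $\C^n$, where $\tau=\log|z|^2$, and put $\xi=1-\Psi'''/\Psi''$. Wu and Zheng \cite{WZ} showed that every smooth function $\xi$ of $|z|^2$ with $\xi(0)=0$, $\xi'>0$ and $\xi<1$ arises from a complete metric of positive bisectional curvature. Given $b>0$, choose $\xi=1-b/\tau$ for large $\tau$. For $b=0$ take $\xi=|z|^2/(1+|z|^2)$. Then $\Psi''\asymp\tau^b$, and
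$$d\asymp\int^\tau\sqrt{\Psi''}\asymp\tau^{1+b/2},\qquad V\asymp(\Psi')^n\asymp\tau^{n(1+b)} .$$
So $\alpha=2n(1+b)/(2+b)$ takes all values in $[n,2n)$. Also $\tau\asymp d^{\,2-\alpha/n}$, in agreement with Theorem \ref{T3}.

\medskip
\noindent{\bf Remark 7.1} Nonnegative bisectional curvature does not suffice for Theorem \ref{T3}. The product of the flat plane with Hamilton's cigar has $n=2$ and $V(r)\asymp r^3$, but $k(r)\asymp r^{-1}$. On this product the flow contracts only one factor, so Lemma \ref{contr} fails.

\end{document}
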